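\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{de}[lemma]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand\bC{{\mathbb C}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\un{{\mathbf 1}}

\title{Amenability, connectedness and classical cocenters}
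\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a connected compact quantum group is coamenable and of Kac type precisely when its center is dual to an amenable discrete group and its cocenter is a cocycle twist of a product of compact simple Lie groups. In particular, a coamenable compact quantum group of Kac type that is absolutely simple in the sense of Wang is a twist of a compact semisimple Lie group. Nothing is assumed about fusion rules or growth. These statements follow from a structure theorem for amenable rigid $C^*$-tensor categories without fusion subcategories.
\end{abstract}

\tableofcontents

\section*{Introduction}

Compact quantum groups include compact groups, duals of discrete groups, deformations of Lie groups, and a large supply of ``free'' examples. Wang defined the simple ones in \cite{W1}. In \cite{W2} he proposed to classify them along the lines of the Killing--Cartan theory, and to understand general compact quantum groups in terms of them. His definition includes connectedness, so as to leave out finite quantum groups, and it also leaves out duals of discrete groups.

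The examples of \cite{W1} are all \emph{almost classical}, meaning that they have the fusion rules of a compact group. Chirvasitu \cite{Ch1,Ch2} showed that this is misleading. He attaches to each compact quantum group a \emph{center}, which is dual to a discrete group, and a \emph{cocenter}, the quotient by the center. He then proves that free unitary groups, quantum reflection groups and arbitrary non-trivial free products have simple cocenters. A Killing--Cartan theorem therefore needs a hypothesis that rules out free behaviour.

One option is to prescribe the fusion rules, as in \cite{KW,NY1}. The Lie group is then present from the start. Here we assume only that the quantum group is coamenable and of Kac type. This class contains all compact groups and the duals of all amenable discrete groups. It allows non-commutative fusion rules, and exponential growth in the sense of \cite{BV}. Our main result is that its connected members are assembled from those two sources alone: \emph{the cocenter of a connected coamenable compact quantum group of Kac type is a cocycle twist of a product of compact simple Lie groups.} The proof takes place in the representation category and makes no use of a fiber functor. The paper is arranged as follows.

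Section \ref{se.prel} fixes notation for tensor categories, Q-systems and half-braidings.

Section \ref{se.cocycles} deals with $1$-cocycles with values in the Drinfeld center, in the sense of \cite{PSV,KRVV}. These stand in for the missing Lie algebra. We produce a harmonic one by the method used for groups in \cite{Sh,Oz}. Evaluating a cocycle on its own coefficient object gives the identities of Proposition \ref{pr.identities}, which are related to those defining Woronowicz's quantum Lie algebras \cite{Wo}.

Section \ref{se.criterion} contains the analysis. Theorem \ref{th.criterion} says that a category is not amenable if it has a harmonic cocycle whose braiding is uniformly far from symmetric. The proof rests on a self-improving Hardy inequality on the fusion graph.

In Section \ref{se.transparent} we draw the algebraic conclusion, Theorem \ref{th.transparent}: in the amenable case, part of a generating Q-system commutes with the coefficient object of the cocycle. This is where Lie groups first appear.

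Section \ref{se.main} proves the main results: Theorem \ref{th.cat} for tensor categories, Theorem \ref{th.main} for quantum groups, and the description of the simple ones in Corollary \ref{cor.simple}. The passage from one Lie group to the whole cocenter uses a tensor product decomposition of Q-systems, Proposition \ref{pr.split}. We do not treat quantum groups that are not of Kac type, and we do not classify the twists of a given Lie group.

\section{Preliminaries}\label{se.prel}

\subsection{Tensor categories and quantum groups}

Our general reference is \cite{NT}. A \emph{tensor category} $\cC$ is an essentially small strict rigid $C^*$-tensor category with simple unit $\un$, direct sums and subobjects. Tensor functors are unitary. We write $\widehat\cC$ for the set of simple objects, $xy$ for $x\otimes y$, $\bar x$ for the conjugate and $d(x)$ for the intrinsic dimension. Traces and rotations of morphisms are taken with standard solutions of the conjugate equations. The normalized partial trace $E_x=\mathrm{id}\otimes\tr_x$ and its left-handed version satisfy the Pimsner--Popa inequality
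\begin{equation}\label{eq.pp}
t\le d(x)^2E_x(t)\otimes 1_x\qquad(t\ge0).
\end{equation}

A \emph{subcategory} is full and closed under products, conjugates, sums and subobjects, and $\langle x\rangle$ is the one generated by $x$. It is \emph{finite} if it has finitely many simples. We call $\cC$ \emph{connected} if it has no non-trivial finite subcategory. The subcategory generated by all $x\bar x$, $x\in\widehat\cC$, is denoted by $\cC_{ad}$. The category is \emph{amenable} if left multiplication $\Lambda_x$ on $\ell^2(\widehat\cC)$ has norm $d(x)$ for all $x$. Amenability passes to subcategories \cite{HI}.

For a compact quantum group $G$ we use the following dictionary. It is connected in Wang's sense if and only if $\Rep G$ is connected. Its cocenter has representation category $(\Rep G)_{ad}$, and its center is dual to the universal grading group of $\Rep G$ \cite[\S2]{Ch2}. It is of Kac type if and only if $d=\dim$, and coamenable if and only if $\|\Lambda_x\|=\dim x$ for all $x$ \cite[\S2.7]{NT}. Finally, $G$ is a \emph{twist} of a compact group $K$ if $\cO(G)$ is a deformation of $\cO(K)$ by a unitary $2$-cocycle. Equivalently, there is a tensor equivalence $\Rep G\simeq\Rep K$ preserving vector space dimensions \cite{BDV}.

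We will use the Doplicher--Roberts theorem \cite{DR}: a tensor category with a unitary symmetry is tensor equivalent to $\Rep K$ for a compact group $K$. (If necessary, one first changes the symmetry by a sign on pairs of odd objects.)

\subsection{Q-systems}\label{subse.q}

A \emph{Q-system} is a $C^*$-Frobenius algebra $(A,m,\iota)$ with $mm^*=1$, and we always require $\dim\Hom(\un,A)=1$. Then $A$ is simple as an algebra, $m^*\iota$ is a standard solution of the conjugate equations, and $d(A)\ge2$ unless $A=\un$. For a subcategory $\cD$, the largest subobject $A\cap\cD$ of $A$ lying in $\cD$ is a Q-subsystem. We call $A\ne\un$ \emph{primitive} if its only Q-subsystems are $\un$ and $A$. Every non-trivial Q-system contains a primitive one.

Q-systems and their bimodules form a $C^*$-$2$-category containing $\cC$; see \cite{BKLR,CHJP}. There every Q-system is $x\bar x$ for a simple $1$-morphism $x$, and its Q-subsystems are the $y\bar y$ coming from factorizations $x\cong yz$. The category $\langle x\bar x\rangle$ is finite, or amenable, if and only if $\langle\bar xx\rangle$ is \cite{Po,HI}.

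\subsection{Half-braidings}

We follow \cite{NY2}. An \emph{ind-object} is a sum $W=\bigoplus_{k\in\widehat\cC}W_k\otimes k$ with Hilbert spaces $W_k$. A subobject is \emph{finite} if it lies in $\cC$. Let $\cZ$ be the braided category of ind-objects equipped with a half-braiding, that is, with unitaries $\sigma_{W,x}:Wx\to xW$ that are natural and multiplicative in $x$. These extend to ind-objects $x$. Rotating the two $x$-legs of $\sigma_{W,x}^*$ gives $\sigma_{W,\bar x}$, and every $W\in\cZ$ has a conjugate $\bar W\in\cZ$.

An object of $\cZ$ extends to the $2$-category of \S\ref{subse.q}: over a Q-system $A$ it is the bimodule $WA$. This is compatible with products and conjugates, and gives unitaries $\sigma_{W,x}$ for all $1$-morphisms $x$ \cite{NY2}. We keep the letter $W$ for the extension.

Morphisms between objects of $\cZ$ are \emph{not} assumed to respect half-braidings. For such a morphism $t:W\to W'$ put
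\[
t^x=\sigma_{W',x}^*(1_x\otimes t)\sigma_{W,x},\qquad \partial_xt=t^x-t\otimes1_x .
\]
We often write $t$ for $t\otimes 1_x$. The function $x\mapsto\|\partial_xt\|$ is subadditive on products and does not increase on passing to subobjects.

\begin{lemma}\label{le.proj}
Let $p$ be the projection onto a finite subobject $V$ of $W\in\cZ$. Then $\|\partial_xp\|=\|(1-p^x)p\|=\|(1-p)p^x\|$. For simple $k$ we have $\|\partial_{\bar k}p\|\le d(V)\|\partial_kp\|$.
\end{lemma}
\begin{proof}
The first claim holds for any two projections with the same finite trace. For the second, let $f:kV\to Wk$ be the restriction of $(1-p)\sigma_{W,k}^*$. Its rotation $f':V\bar k\to\bar kW$ has norm $\|\partial_{\bar k}p\|$. Simple summands of $V\bar k$ have dimension at least $d(k)/d(V)$, so
\[
\|f'\|^2d(k)/d(V)\le\Tr(f'^*f')=\Tr(f^*f)\le\|f\|^2d(k)d(V).\qedhere
\]
\end{proof}

\begin{de}\label{def.NT}
Let $Z\cong\bar Z$ in $\cZ$, and let $W,W'$ range over finite direct sums of tensor powers of $Z$. We write $\cN=\cN(Z)$ for the subcategory of objects that embed in some $W$. An object $x$ is \emph{transparent} if $\partial_xt=0$ for all $t:W\to W'$. Transparent objects form a subcategory $\cT=\cT(Z)$.
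\end{de}

For $n\in\cN$ and $x\in\cT$, the half-braiding restricts to a unitary $nx\to xn$. It does not depend on the embedding of $n$, and it is natural and multiplicative in both variables. Hence the product $\cN\boxtimes\cT\to\cC$ is a tensor functor, and $\cN\cap\cT$ is braided. We use the same definitions and letters at every object of the $2$-category.

\section{Harmonic cocycles}\label{se.cocycles}

In this section and the next, $\cC$ is generated by an object $X\cong\bar X$ containing $\un$.

\begin{de}
A \emph{cocycle} with values in $Z\in\cZ$ is a natural family $c_x:x\to Zx$ with
\begin{equation}\label{eq.cocycle}
c_{xy}=c_x\otimes1_y+(\sigma_{Z,x}^*\otimes1_y)(1_x\otimes c_y).
\end{equation}
It is a \emph{coboundary} if $c_x=\partial_x\eta$ for some $\eta:\un\to Z$. It is \emph{harmonic} (for $X$) if $E_X(c_X)=0$. It is \emph{real} if $(c_x^*\otimes1)(\sigma_{Z,x}^*\otimes1)(1\otimes c_y)$ is self-adjoint for all $x,y$. The \emph{support} $S_x$ is the smallest subobject of $Z$ such that $c_x$ factors through $S_xx$.
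\end{de}

The support is finite, being the range of the rotated morphism $x\bar x\to Z$. By \eqref{eq.cocycle}, a cocycle is determined by $c_X$, and a harmonic one is harmonic for all powers of $X$. A harmonic coboundary vanishes, because
\[
E_X(|\partial_X\eta|^2)=-2\re\eta^*E_X(\partial_X\eta).
\]
The model to keep in mind is $\cC=\Rep K$, with $Z$ the dual of the Lie algebra and $c_x$ the infinitesimal action on $x$.

\begin{lemma}\label{le.inner}
If no non-trivial simple summand of a Q-system $A$ occurs in $Z$, then every cocycle with values in $Z$ restricts to a coboundary on $\langle A\rangle$.
\end{lemma}
\begin{proof}
By naturality $c_A\iota=0$ and $c_A=(1\otimes m)c_{AA}m^*$. Expanding by \eqref{eq.cocycle} writes $c_A$ as the sum of a right and a left $A$-module map $A\to ZA$. These take opposite values $\zeta,-\zeta:\un\to ZA$ on the unit. By hypothesis $\zeta=\eta\otimes\iota$, and so $c_A=-\partial_A\eta$.
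\end{proof}

\begin{proposition}\label{pr.exists}
If $\cC$ is infinite and amenable, there is a non-zero real harmonic cocycle $c$ with values in some $Z\cong\bar Z$, such that the supports $S_x$ span a dense subobject of $Z$.
\end{proposition}
\begin{proof}
The regular half-braiding $Z_{reg}$ of \cite[\S\S3--4]{NY2} has $\Hom(\un,Z_{reg})=\ell^2(\widehat\cC)$, and on this space $\eta\mapsto E_X(\eta^X)$ is the operator $M=\Lambda_X/d(X)$. By amenability $1$ lies in the spectrum of $M$. It is not an eigenvalue, since an eigenvector would be proportional to $d$. Choose $\varepsilon_n\searrow0$ and unit vectors $\eta_n$ in the spectral subspace of $1-M$ for $[\varepsilon_n,2\varepsilon_n]$. The coboundaries $c^n_x=\varepsilon_n^{-1/2}\partial_x\eta_n$ satisfy
\[
2\le\tr_X|c^n_X|^2\le4,\qquad\|E_X(c_X^n)\|\le2\varepsilon_n^{1/2}.
\]

Replace $Z_{reg}$ and $\eta_n$ by their direct sums with their conjugates. Conjugating $\eta$ replaces $\phi_x=\eta^*\eta^x\in\End(x)$ by its adjoint. So the bounds change by a factor of at most $2$, and the $\phi_x$ become self-adjoint. For the coboundary of $\eta$, the morphism in the definition of reality is
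\[
\phi_x\otimes1+1\otimes\phi_y-\phi_{xy}-\eta^*\eta .
\]
Hence the $c^n$ are now real.

Take ultrapowers of the multiplicity spaces. The half-braiding passes to the ultrapower, since each isotypic component of $Wx$ involves only finitely many $W_k$. By \eqref{eq.cocycle} each sequence $(c^n_x)_n$ is bounded, and the limit is a non-zero real harmonic cocycle.

Let $Z$ be the closed span of its supports. By \eqref{eq.cocycle}, the inverse half-braiding maps $xS_y$ into $(S_x+S_{xy})x$. This and its rotation show that $Z\in\cZ$. Conjugation takes the rotated morphism $x\bar x\to W$ of $\partial_x\eta$ to that of $\partial_x\bar\eta$. So exchanging the two direct summands gives $Z\cong\bar Z$.
\end{proof}

Now fix a real harmonic cocycle, and write $E=E_X$ and $\partial=\partial_X$. For simple $k$ let $\psi(k)=c_k^*c_k\in[0,\infty)$. By naturality $c$ can be evaluated on $Z$ itself. Put
\begin{align*}
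\Sigma&=\sigma_{Z,Z}^2\in\End(ZZ),&T&=\sigma_{Z,Z}\,c_Z:Z\to ZZ,&U&=(1-\Sigma^*)T,\\
b&=1_Z\otimes c_X:ZX\to ZZX,&D&=(1-\Sigma)b,&\Psi&=T^*T,\\
\kappa&=E(D^*D)\in\End(Z),&\rho&=E(c_Xc_X^*)\in\End(Z).
\end{align*}
The operator $\Psi$ is the scalar $\psi(k)$ on the $k$-isotypic component, so it commutes with $\End(Z)$. The operators $T,U,\Psi$ may be unbounded. All of the above preserve the union of the tensor products of finite subobjects, and identities are read on that domain. The operator $\kappa$ measures how far the braiding of $Z$ is from being symmetric, and $\rho$ has range $S_X$.

\begin{proposition}\label{pr.identities}
We have
\[
\partial T=D,\qquad E(\partial\Psi)=\kappa,\qquad\partial\Psi=2b^*U-2b^*\Sigma^*D .
\]
Moreover, $|\psi(k)^{1/2}-\psi(l)^{1/2}|\le2\|c_X\|$ for simples $k,l$ with $\Hom(kX,Xl)\neq0$.
\end{proposition}
\begin{proof}
Naturality gives $c_{ZX}=(1\otimes\sigma_{Z,X}^*)c_{XZ}\sigma_{Z,X}$. Expand both sides by \eqref{eq.cocycle}. Naturality of the half-braiding with respect to $c_X$ gives $(1\otimes\sigma_{Z,X}^*)(c_X\otimes1)\sigma_{Z,X}=\sigma_{Z,Z}b$. After composing with $\sigma_{Z,Z}$ we get
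\begin{equation}\label{eq.T}
T+b=\Sigma b+T^X,
\end{equation}
which is the first identity. Thus $\partial\Psi=T^*D+D^*T+D^*D$, and $E(D)=0$ by harmonicity. This gives the second.

By reality, $b^*T$ and $(\Sigma b)^*T^X$ are self-adjoint. Multiplying each side of \eqref{eq.T} by its adjoint gives $\Psi+2b^*T=\Psi^X+2b^*\Sigma^*(T+D)$, which is the third identity. For the last claim, restrict \eqref{eq.cocycle} to a common simple summand of $kX$ and $Xl$.
\end{proof}

\section{A criterion for non-amenability}\label{se.criterion}

For a morphism $v:k\to Z$ with $k$ simple, write $\|v\|_\kappa=\|\kappa^{1/2}v\|$. The aim of this section is the following.

\begin{theorem}\label{th.criterion}
Let $c$ be a non-zero real harmonic cocycle. Suppose that for some constant $C$:
\begin{itemize}
\item[(N1)] $\|\partial(vv^*)\|\le C\|v\|_\kappa$ for every isometry $v$ from a simple object into $Z$;
\item[(N2)] $\rho\le C\kappa$;
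\item[(N3)] $1_{\Psi>0}\le C\kappa$.
\end{itemize}
Then $\cC$ is not amenable.
\end{theorem}

We assume (N1)--(N3) and amenability, and work towards a contradiction. Constants $C,C_i$ depend only on $X$, $c$ and the constant in the hypotheses.

Fix $R_0\ge\max(1,4\|c_X\|^2)$ such that $\Psi\le R_0$ on $S_X$. For $R\ge R_0$ put $\chi_R=\chi(\sqrt{\Psi/R})$, where $\chi$ is $1$ on $[0,2]$, is $0$ on $[3,\infty)$, and is linear in between.

\begin{lemma}\label{le.comm}
\begin{itemize}
\item[(a)] If $0\le t\in\End(Z)$ commutes with $\kappa$, then $E(|\partial t|^2)\le C\|t\|^2\kappa$.
\item[(b)] If $p=1_{\kappa>s^2}$, then $E(|\partial p|^2)\le C\min(\kappa,s^2)$.
\item[(c)] $E(|\partial\chi_R|^2)\le CR^{-1}\kappa\,1_{R<\Psi\le16R}$.
\end{itemize}
\end{lemma}
\begin{proof}
In each case it suffices to estimate $\|(\partial t)v\|$ for morphisms $v:k\to Z$ with $k$ simple.

(a) Let $p$ be a projection. If $v$ is an isometry into the range or kernel of $p$, then $\|(\partial p)v\|\le\|\partial(vv^*)\|$. So if $p$ commutes with $\kappa$, (N1) gives $\|(\partial p)v\|\le C\|v\|_\kappa$ for all $v$. Now write $t=\int_0^{\|t\|}1_{t>s}\,ds$.

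(b) For isometries $v$ into the kernel of $p$, (N1) gives $\|p\,\sigma_{Z,X}^*(1\otimes v)\|\le Cs$. By the left-handed version of \eqref{eq.pp}, $\|(1-p^X)p\|\le Cs$. Use this on $pv$, and use (a) on $(1-p)v$.

(c) Let $v$ be an isometry, and let $\alpha$ be the value of $\chi_R$ on $k$. Then $(\partial\chi_R)v=(\chi_R^X-\alpha)(1-(vv^*)^X)v$. The morphism $(1-(vv^*)^X)v$ has norm at most $C\|v\|_\kappa$. By Proposition \ref{pr.identities} it lies in the spectral subspace where $(\Psi^X)^{1/2}$ is within $2\|c_X\|$ of $\psi(k)^{1/2}$.
\end{proof}

\subsection{Sections over the fusion graph}

For simples $z,y$ choose an orthonormal basis of isometries $\theta_e:z\to Xy$. Call $e$ an \emph{edge} from $z$ to $y$, and give it the weight $\nu(e)=d(z)d(y)/d(X)$. In sums over edges, $z$ and $y$ always denote the source and the target.

Rotating $\theta_e^*$ and multiplying by $(d(y)/d(z))^{1/2}$ gives an orthonormal basis of isometries $y\to\bar Xz\cong Xz$. We call these the \emph{reversed} edges. For fixed $z$ their range projections add up to $1$. Hence, for $t:WX\to W'X$,
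\begin{equation}\label{eq.average}
\sum_{e\text{ from }z}\nu(e)\,(1\otimes\theta_e^*)(t\otimes1_y)(1\otimes\theta_e)=d(z)^2E(t)\otimes1_z .
\end{equation}
The numbers $\nu(e)/d(z)^2\ge d(X)^{-2}$ are the transition probabilities of a Markov operator $P$ on $\ell^2(\widehat\cC,d^2)$. It is unitarily equivalent to $\Lambda_X/d(X)$.

Let $\lambda>0$ be small. By amenability, the compression of $P$ to some finite set has an eigenvector $f\ge0$ with eigenvalue at least $1-\lambda$. Put $\xi=\sum_{n\ge0}2^{-n}P^nf$. Then $\xi>0$ and $(1-\lambda)\xi\le P\xi\le2\xi$. In particular $\xi(y)\le C\xi(z)$ along every edge. Define
\[
\pi(z)=d(z)^2\xi(z)^2,\qquad\omega(e)=\nu(e)\xi(z)\xi(y),\qquad\gamma(e)=1-\xi(z)/\xi(y),
\]
and normalize so that $\sum\pi=1$. We have $C^{-1}\pi(z)\le\omega(e)\le C\pi(z)$ and $|\gamma|\le C$, uniformly in $\lambda$. Word length has a finite second moment for $\pi$, because of the factors $2^{-n}$.

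For a bounded real function $\zeta$ on $\widehat\cC$,
\[
\sum_e\nu\,\big((\zeta\xi)(z)-(\zeta\xi)(y)\big)^2-\sum_e\omega\,(\zeta(z)-\zeta(y))^2=2\langle(1-P)\xi,\zeta^2\xi\rangle\le2\lambda\sum\pi\zeta^2 .
\]
This gives the Caccioppoli inequality
\begin{equation}\label{eq.cacc}
\sum_e\omega\gamma^2\zeta(z)^2\le C\sum_e\omega\,(\zeta(z)-\zeta(y))^2+C\lambda\sum\pi\zeta^2 .
\end{equation}

A \emph{section} is a finitely supported family $a_z:z\to Z^{\otimes n}z$, for some $n\ge1$, with values in tensor products of finite subobjects of $Z$. Morphisms out of $z$ carry the inner product $\langle f,g\rangle=g^*f$ and the norm $|f|$. Operators on $Z$ act on the \emph{last} factor $Z$. Thus $Ua$ is a section with $n$ increased by one. It matters that all estimates below are uniform in $n$.

On an edge, a section gives two morphisms $z\to Z^{\otimes n}Xy$:
\[
a_0=(1\otimes\theta_e)a_z,\qquad a_1=(\sigma_{Z^{\otimes n},X}^*\otimes1_y)(1_X\otimes a_y)\theta_e .
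\]
Their norms are $|a_z|$ and $|a_y|$. Put $\nabla a=a_1-a_0$. Since $(ta)_0=ta_0$ and $(ta)_1=t^Xa_1$,
\begin{equation}\label{eq.leibniz}
\nabla(ta)=t^X\nabla a+(\partial t)a_0 .
\end{equation}
By \eqref{eq.average}, $|ta_0|^2\le C\langle E(t^*t)a_z,a_z\rangle$ for $t$ defined on $ZX$.

For a second section $a'$, the value of $\langle a_1,a'_0\rangle$ on an edge equals that of $\langle a_0,a'_1\rangle$ on the reversed edge. Indeed, both are $d(z)^{-1}$ times the same closed diagram, because $\sigma_{W,\bar X}$ is the rotation of $\sigma_{W,X}^*$. Therefore
\begin{equation}\label{eq.reverse}
\sum_e\omega\langle a_1,a'_0\rangle=\sum_e\omega\langle a_0,a'_1\rangle .
\end{equation}

Finally, write $q(z)=\langle\kappa a_z,a_z\rangle$, and define
\[
\cE(a)=\sum_e\omega|\nabla a|^2,\quad Q(a)=\sum\pi q,\quad Q_R(a)=Q(1_{\Psi\le R}a),\quad\cR(a)=\sum_z\pi(z)\langle\rho a_z,a_z\rangle .
\]

\begin{lemma}\label{le.drift}
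Let $\delta>0$. If $\lambda$ is small enough, then $\sum_e\omega\gamma^2q(z)\le C\cE(a)+\delta Q(a)$ for every section $a$, with $C$ independent of $\delta$.
\end{lemma}
\begin{proof}
We apply \eqref{eq.cacc} to a slowly varying substitute for $\sqrt q$. Fix a large integer $L$. The intervals $J=(s/L^2,sL]$, for $s=L^{-3l}$ and $1\le l\le L$, are disjoint. So for one of them the function $q_J=\langle\kappa1_J(\kappa^{1/2})a,a\rangle$ satisfies $\sum\pi q_J\le Q(a)/L$. With this $s$ put
\[
p=1_{\kappa>s^2},\qquad t=(L/s)\,\kappa^{1/2}\,1_{\kappa^{1/2}\le s/L^2},\qquad\zeta=\max(|pa|,|ta|).
\]
Then $\|t\|\le1/L$, $q\le C\zeta^2+q_J$, and $\zeta^2\le L^{6L+2}q$. By \eqref{eq.leibniz} and Lemma \ref{le.comm},
\begin{align*}
|\nabla(ta)|^2&\le2|\nabla a|^2+Cq(z)/L^2,\\
|\nabla(pa)|^2&\le2|\nabla a|^2+C\big((s/L)^2|ta_z|^2+q_J(z)+q(z)/L^2\big).
\end{align*}
If $\zeta(z)=|ta_z|$, then $\zeta(z)-\zeta(y)\le|\nabla(ta)|$. Otherwise $\zeta(z)-\zeta(y)\le|\nabla(pa)|$, and $s^2|ta_z|^2\le s^2|pa_z|^2\le q(z)$. In both cases
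\[
(\zeta(z)-\zeta(y))_+^2\le C\big(|\nabla a|^2+q_J(z)+q(z)/L^2\big).
\]
Sum over edges, using the symmetry of $\omega$, and apply \eqref{eq.cacc}. This bounds $\sum\omega\gamma^2q(z)$ by $C\cE(a)+C(L^{-1}+\lambda L^{6L+2})Q(a)$. Choose $L$ first and then $\lambda$.
\end{proof}

From now on $\lambda$ is small enough in terms of $\delta$ for this lemma to apply.

\begin{lemma}\label{le.uncertainty}
Every section satisfies $Q(a)^2\le C\big(Q(a)+\cR(Ua)\big)\big(\cE(a)+\delta Q(a)\big)$.
\end{lemma}
\begin{proof}
Write $\beta=\partial\Psi$. The third identity of Proposition \ref{pr.identities} gives
\begin{equation}\label{eq.beta}
\sum\omega|\beta a_0|^2\le C\big(Q(a)+\cR(Ua)\big).
\end{equation}
We have $\langle\beta a_0,a_1\rangle=\langle a_0,(\Psi a)_1\rangle-\langle(\Psi a)_0,a_1\rangle$, so $\re\sum\omega\langle\beta a_0,a_1\rangle=0$ by \eqref{eq.reverse}. Since $E(\beta)=\kappa$, \eqref{eq.average} gives
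\[
Q(a)=\sum\omega(1-\gamma)\langle\beta a_0,a_0\rangle=-\re\sum\omega\langle\beta a_0,\nabla a\rangle-\sum\omega\gamma\langle\beta a_0,a_0\rangle .
\]
Split $a=a'+a''$ with $a'=1_{\Psi=0}a$. By (N3), $|a''|^2\le Cq$. Since $Ta'=0$, we have $|\beta a'_0|\le C|Da'_0|\le C\sqrt{q(z)}$ and $\langle\beta a'_0,a'_0\rangle=|Da_0'|^2$. Hence
\[
|\langle\beta a_0,a_0\rangle|\le C\sqrt{q(z)}\,\big(\sqrt{q(z)}+|\beta a_0|\big).
\]
Apply Cauchy--Schwarz to both sums, and use \eqref{eq.beta} and Lemma \ref{le.drift}.
\end{proof}

\subsection{The Hardy inequality}

\begin{proof}[Proof of Theorem \ref{th.criterion}]
For $B\ge1$ and $\mu\ge0$, let $H(B,\mu)$ be the statement
\[
\cR(g)\le B\,\cE(g)+\mu\,Q(g)\quad\text{for all sections }g.
\]
We prove $H(B,0)$ with $B$ independent of $\lambda$, and then test it on $c$.

Given $g$ and $R\ge R_0$, put $a=\chi_Rg$. By \eqref{eq.leibniz} and Lemma \ref{le.comm}(c),
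\begin{equation}\label{eq.cut}
Q_R(g)\le Q(a),\qquad R\,\cE(a)\le2R\,\cE(g)+C\big(Q_{16R}(g)-Q_R(g)\big).
\end{equation}
By (N3), $|Ta|^2\le CRq$. Also $\nabla(Ua)=(1-\Sigma^*)(T^X\nabla a+Da_0)$, and $\nabla a$ lies in the spectral subspace $\Psi^X\le16R$. So
\begin{equation}\label{eq.U}
Q(Ua)+\cR(Ua)\le CR\,Q(a),\qquad\cE(Ua)\le C\big(R\,\cE(a)+Q(a)\big).
\end{equation}
By (N2) and the choice of $R_0$, we have $\cR\le C_1Q_{R_0}$ for some $C_1\geq 1$.

\medskip
{\bf (Step 1)} \emph{For each $\mu>0$ there is $B$ such that $H(B,\mu)$ holds for all small $\delta$.}
Lemma \ref{le.uncertainty} and \eqref{eq.U} give $Q(a)\le CR(\cE(a)+\delta Q(a))$. Hence $Q(a)\le CR\,\cE(a)$ when $R\delta$ is small. We insert this in \eqref{eq.cut} and move the multiple of $Q_R$ to the left, as in the classical hole-filling argument. This gives
\[
Q_R(g)\le\vartheta\,Q_{16R}(g)+CR\,\cE(g)
\]
for a constant $\vartheta<1$. Iterate $j$ times starting at $R_0$, where $C_1\vartheta^j\le\mu$.

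\medskip
{\bf (Step 2)} \emph{There is a constant $\varepsilon>0$ such that, if $H(B,\mu)$ holds and
\begin{equation}\label{eq.small}
\max(B/R,\ B\delta,\ \mu,\ \mu R\delta)\le\varepsilon,
\end{equation}
then for all $g$}
\begin{equation}\label{eq.rec}
\frac{Q_R(g)}R\le\cE(g)+\frac12\cdot\frac{Q_{16R}(g)}{16R}.
\end{equation}
We may assume $Q(a)>0$. Put $\tau=R\,\cE(a)/Q(a)$. By \eqref{eq.cut} there is a constant $\tau_0$ such that $\tau\ge\tau_0$ implies \eqref{eq.rec}. Apply $H(B,\mu)$ to $Ua$, and use \eqref{eq.U} and Lemma \ref{le.uncertainty}. We find
\[
1\le C\big(B(1+\tau)+\mu R\big)(\tau/R+\delta).
\]
If $\tau<\tau_0$, the right hand side is at most $C(B/R+B\delta+\mu+\mu R\delta)$. This is less than $1$ when $\varepsilon$ is small.

\medskip
{\bf (Step 3)} \emph{There is $B$ such that $H(B,0)$ holds for all small $\delta$.}
Step 1 gives $H(B_1,\varepsilon)$ for some $B_1$. Put $R_1=\max(R_0,B_1/\varepsilon)$. By Step 2, for small $\delta$ the inequality \eqref{eq.rec} holds whenever $R_1\le R\le1/\delta$.

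Suppose \eqref{eq.rec} holds for $R=16^iR_1$ with $0\le i<j$. Chaining these inequalities gives $Q_{R_1}\le2R_1\cE+32^{-j}Q$, and hence
\begin{equation}\label{eq.Hj}
H(2C_1R_1,\ C_132^{-j}).
\end{equation}
For these parameters and $R=16^jR_1$, the maximum in \eqref{eq.small} is at most $2C_1\max(16^{-j},R_1\delta)$.

Fix $j_0$ with $2C_116^{-j_0}\le\varepsilon$, and take $\delta\le16^{-j_0}/R_1$. Then \eqref{eq.rec} holds at $R=16^jR_1$ for $j\le j_0$ by the first paragraph. It holds for all larger $j$ by induction and Step 2. Letting $j\to\infty$ in \eqref{eq.Hj} gives $H(2C_1R_1,0)$.

\medskip
{\bf (Step 4)} Fix $B$ and $\delta$ as in Step 3, and let $g_z=c_z$. Its norm grows at most linearly in word length, so $\sum\pi|g|^2<\infty$. The forms $\cE$ and $\cR$ are bounded for this norm. Hence $\cR(g)\le B\cE(g)$ by truncation.

Naturality and \eqref{eq.cocycle} give $g_0-g_1=(c_X\otimes1)\theta_e$. By \eqref{eq.average}, $\cE(g)\ge C^{-1}\tr_X|c_X|^2>0$. By \eqref{eq.average} and harmonicity, $\sum\omega(1-\gamma)\langle g_0-g_1,g_0\rangle=0$. Taking $\zeta=1$ in \eqref{eq.cacc} gives $\sum\omega\gamma^2\le C\lambda$. Therefore
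\[
\cE(g)=2\re\sum\omega\langle g_0-g_1,g_0\rangle=2\re\sum\omega\gamma\langle\theta_e,(c_X^*\otimes1)g_0\rangle\le C\sqrt{\lambda\cR(g)}\le C\sqrt{\lambda B\cE(g)} .
\]
So $\cE(g)\le C\lambda B$. This contradicts the lower bound when $\lambda$ is small.
\end{proof}

\section{Transparent objects}\label{se.transparent}

Next we determine how the hypotheses of Theorem \ref{th.criterion} can fail.

\begin{theorem}\label{th.transparent}
Let $\cC$ be infinite, amenable and generated by Q-systems $A_1,\dots,A_r$. Assume that $r=1$, or that no $\langle A_i\rangle$ has a non-trivial grading. Let $(Z,c)$ be as in Proposition \ref{pr.exists} for the generator $X_0=\bigoplus A_i$. If $\cN(Z)$ and $\cT(Z)$ together generate $\cC$, then $A_i\cap\cN\cap\cT\ne\un$ for some $i$.
\end{theorem}
\begin{proof}
Suppose not. We verify (N1)--(N3) for a power $X$ of $X_0$. The supports $S=S_X$ increase to $Z$, so we can choose $X$ with two properties.
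\begin{itemize}
\item[(i)] Every object embeds in a sum of products of copies of $S$ and transparent objects.
\item[(ii)] For each non-trivial simple $j\in\cN$ occurring in $X_0$, there is a projection $p$ onto a subobject of a finite sum of tensor powers of $S$ with $\partial_jp\neq0$.
\end{itemize}
Property (i) can be arranged because $\cC$ is finitely generated and $Z\cong\bar Z$. For (ii), there are finitely many such $j$, and none is transparent. As $X$ grows, the projections in question span a weakly dense subspace of each $\End(W)$ in Definition \ref{def.NT}.

Below, $v:k\to Z$ is an isometry and $k$ is simple.

\medskip
{\bf (Step 1: N1)} By definition,
\[
v^*\kappa v=(\mathrm{id}\otimes\Tr_S)\big(|(1-\Sigma)(v\otimes\rho^{1/2})|^2\big),
\]
and $\rho$ is invertible on $S$. So \eqref{eq.pp} shows that $\sigma_{Z,Z}$ and $\sigma_{Z,Z}^*$ differ by at most $C\|v\|_\kappa$ on $v(k)\otimes S$. Since $\sigma_{Z,Z}^*$ maps $v(k)\otimes Z$ onto $Z\otimes v(k)$, this estimate can be iterated.

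Let $W$ be a finite sum of tensor powers of $Z$. Let $w:V\to W$ be an isometry into the corresponding sum of powers of $S$. The iteration shows that
\[
\sigma_{Z,W}(v\otimes w)=(w\otimes1)\sigma_{Z,V}(v\otimes1)\quad\text{and}\quad\sigma_{W,Z}^*(v\otimes w)=(1\otimes v)\sigma_{W,k}^*(1\otimes w)
\]
differ by at most $C_w\|v\|_\kappa$. The first is killed by $(1-ww^*)\otimes1$, and the second by $1\otimes(1-vv^*)$. By Lemma \ref{le.proj},
\begin{equation}\label{eq.both}
\|\partial_V(vv^*)\|\le C_w\|v\|_\kappa,\qquad\|\partial_k(ww^*)\|+\|\partial_{\bar k}(ww^*)\|\le C_w\|v\|_\kappa ,
\end{equation}
with constants independent of $k$ and $v$.

The first estimate and (i) give $\|\partial_x(vv^*)\|\le C_x\|v\|_\kappa$ for every $x$, and in particular (N1). The second estimate and (ii) give $\varepsilon>0$ such that
\begin{equation}\label{eq.slow}
\|v\|_\kappa<\varepsilon\ \Longrightarrow\ k,\ k\bar k\text{ and }\bar kk\text{ contain no non-trivial simple summand of }X_0 .
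\end{equation}
We shrink $\varepsilon$ so that $\|v\|_\kappa<\varepsilon$ also implies $\|\partial_{X_0}(vv^*)\|<1/4$.

\medskip
{\bf (Step 2: N2)} The operator $\rho$ involves finitely many simples. So if (N2) fails, there are a simple $k$ and isometries $v_n:k\to Z$ such that $s_n=\|\rho^{1/2}v_n\|>0$ and $\|v_n\|_\kappa/s_n\to0$. Put
\[
\sigma^n_x=(1\otimes v_n^*)\sigma_{Z,x}(v_n\otimes1),\qquad c^n_x=s_n^{-1}(v_n^*\otimes1)c_x .
\]
By Step 1, $\sigma^n$ satisfies the axioms of a unitary half-braiding up to $O(\|v_n\|_\kappa)$, and $c^n$ satisfies \eqref{eq.cocycle} up to $O(\|v_n\|_\kappa/s_n)$. Also $E_X(c_X^nc_X^{n*})=1$, so each sequence $(c^n_x)_n$ is bounded. A subsequence converges to a half-braiding on $k$ and a non-zero harmonic cocycle $c'$ with values in $k$.

By \eqref{eq.slow} and Lemma \ref{le.inner}, $c'$ is a coboundary on each $\langle A_i\rangle$. If $r=1$, it is a harmonic coboundary, hence zero. If $k\neq\un$, there are no non-zero coboundaries. In the remaining case the half-braiding on $k=\un$ is a grading by the circle group. It is trivial on each $\langle A_i\rangle$, so the coboundaries vanish again. Thus $c'=0$, a contradiction.

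\medskip
{\bf (Step 3)} \emph{If $\|v\|_\kappa<\varepsilon$, there is a unitary $u:kX_0\to X_0k$ with}
\begin{equation}\label{eq.biunitary}
E_{X_0}\big((1\otimes u^*)(c_{X_0}\otimes1_k)u\big)=0 .
\end{equation}
Let $A=A_i$. The bimodule $ZA$ has left action $\alpha=(1\otimes m)(\sigma_{Z,A}^*\otimes1)$, and $p=vv^*\otimes1_A$ is a right module projection. The average
\[
\alpha(1_A\otimes p)\alpha^*=(1\otimes m)\big((vv^*)^A\otimes1_A\big)(1\otimes m^*)
\]
is a self-adjoint bimodule map within $1/4$ of $p$. Its spectral projection for $(1/2,\infty)$ is therefore equivalent to $p$. So there is an $A$-bimodule $M$ whose underlying object is isomorphic to $kA$.

Extend an isometry $k\to M$ to a right module map $f_r:kA\to M$ and a left module map $f_l:Ak\to M$. By \eqref{eq.slow}, the spaces $\Hom(\bar kk,A)$ and $\Hom(k\bar k,A)$ are one-dimensional, so the modules $kA$ and $Ak$ are simple. Hence $f_r$ and $f_l$ are multiples of isometries. The multiples agree, by restriction to $k$, and both maps are onto, by dimension. So $u_i=f_l^{-1}f_r$ is unitary. The bimodule axioms give
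\[
u_i(1\otimes\iota)=\iota\otimes1,\qquad u_i(1\otimes m)=(m\otimes1)(1\otimes u_i)(u_i\otimes1).
\]
By unitarity, $(1\otimes u_i)(u_i\otimes1)(1_k\otimes m^*\iota)=m^*\iota\otimes1_k$. Computing partial traces with $m^*\iota$, we get
\[
E_A\big((1\otimes u_i^*)(c_A\otimes1)u_i\big)=E_A(c_A)\otimes1_k .
\]
Take $u=\bigoplus u_i$ and use harmonicity.

\medskip
{\bf (Step 4: N3)} We show that $\|v\|_\kappa<\varepsilon$ forces $c_k=0$. Naturality of $c$ with respect to $u$ reads
\[
c_k\otimes1+(\sigma_{Z,k}^*\otimes1)(1\otimes c_{X_0})=(1\otimes u^*)(c_{X_0}\otimes1)u+f,
\]
where $f=(1\otimes u^*)(\sigma_{Z,X_0}^*\otimes1)(1\otimes c_k)u$. By harmonicity and \eqref{eq.biunitary}, $E_{X_0}(f)=c_k$. Since $f^*f=\psi(k)$, it follows that $E_{X_0}(|f-c_k\otimes1|^2)=0$, so $f=c_k\otimes1$. Thus $\sigma_{Z,X_0}^*$ maps $X_0S_k$ into $S_kX_0$.

By Lemma \ref{le.proj}, the projection $p$ onto $S_k$ then commutes with the half-braiding. So $p\kappa=E(\partial(p\Psi))$, which has trace zero because $S_k$ is finite. Hence $\kappa p=0$, and $\rho p=0$ by (N2). The cocycle $pc$ therefore vanishes on $X$, and so everywhere. In particular $c_k=pc_k=0$.

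Theorem \ref{th.criterion} now contradicts amenability.
\end{proof}

The following consequence starts the induction in the next section.

\begin{proposition}\label{pr.primitive}
Let $B$ be a primitive Q-system with $\langle B\rangle$ infinite and amenable. Then $\langle B\rangle\simeq\Rep K$ for a compact Lie group $K$ whose identity component has trivial centralizer. Moreover, $B$ is not commutative for any unitary braiding of $\langle B\rangle$.
\end{proposition}
\begin{proof}
Take $(Z,c)$ as in Proposition \ref{pr.exists} for $X=B$. Since $c$ is not a coboundary, Lemma \ref{le.inner} gives $B\cap\cN\ne\un$. So $\cN=\langle B\rangle$. Theorem \ref{th.transparent} gives $B\cap\cT\neq\un$, so $\cT=\langle B\rangle$ as well. Then $\partial\Psi=0$, and hence $D=0$, for every power $X$ of $B$. As the supports exhaust $Z$, this means $\Sigma=1$. The braiding of $\cN\cap\cT=\langle B\rangle$ is thus a symmetry, and $\langle B\rangle\simeq\Rep K$.

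Now $B$ is a finite-dimensional $C^*$-algebra with a faithful ergodic action of $K$. So $K$ is an infinite Lie group. The fixed algebra of $K^0$ is a proper invariant subalgebra, hence trivial. As $K^0$ fixes the center of $B$, we get $B=M_n(\bC)$ with $n\ge2$. If $\mathrm{Ad}\,u$ commutes with $K^0$, then $K^0$ multiplies $u$ by $n$-th roots of unity. By connectedness it fixes $u$, so $u$ is a scalar.

A unitary half-braiding on a finite-dimensional $K$-module amounts to a conjugation-equivariant $*$-representation of $\cO(K)$ on that module. Its spectrum is a finite union of finite conjugacy classes. Such classes centralize $K^0$, so they are trivial. Hence the flip is the only unitary braiding of $\Rep K$, and $M_n(\bC)$ is not commutative for it.
\end{proof}

\section{Classical cocenters}\label{se.main}

Here is the main theorem in categorical form.

\begin{theorem}\label{th.cat}
If $\cC$ is a connected amenable tensor category, then $\cC_{ad}\simeq\Rep K$, where $K$ is a possibly infinite product of compact connected centerless simple Lie groups.
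\end{theorem}

We postpone the proof and first translate the statement.

\begin{theorem}\label{th.main}
A connected compact quantum group is coamenable and of Kac type if and only if its center is dual to an amenable discrete group and its cocenter is a twist of a product of compact connected centerless simple Lie groups.
\end{theorem}
\begin{proof}
A compact quantum group is coamenable if and only if its discrete dual is amenable \cite{To}. An extension is amenable if and only if its two terms are \cite{Cr}. So $G$ is coamenable if and only if its center and cocenter are.

If $G$ is coamenable and of Kac type, then $\Rep G$ is amenable and Theorem \ref{th.cat} applies. The equivalence preserves $d=\dim$, so the cocenter is a twist of $K$. Conversely, a twist of a compact group is coamenable and of Kac type. If the cocenter is of Kac type, then $d(x\bar x)=\dim(x\bar x)$ for every simple $x$, so $G$ is of Kac type too.
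\end{proof}

As in \cite{Ch2}, \emph{simple} means having no non-trivial proper normal quantum subgroup. Wang's \emph{absolutely simple} quantum groups are the connected simple compact matrix quantum groups with no non-trivial one-dimensional representation. His \emph{property F} asks that every Hopf subalgebra come from a normal quantum subgroup.

\begin{corollary}\label{cor.simple}
Let $G$ be connected, simple, coamenable and of Kac type. Then $G$ is the dual of a torsion-free simple amenable group, or a twist of a group $K$ as in Theorem \ref{th.cat}. If $G$ is absolutely simple, it is a twist of a compact connected centerless semisimple Lie group, and in particular it is almost classical. If it also has property F, that Lie group is simple.
\end{corollary}
\begin{proof}
The center is normal, so $G$ equals its center or its cocenter. Absolute simplicity excludes the first case, and finite generation makes $K$ a finite product. Each factor of $K$ gives a Hopf subalgebra, so under property F there is only one factor.
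\end{proof}

We turn to the proof of Theorem \ref{th.cat}. The idea is that every self-conjugate object of $\cZ$ splits the Q-systems $x\bar x$ into two commuting factors. The class suited to induction is the following.

\begin{de}
A Q-system $A=x\bar x$ is \emph{clean} if every non-trivial Q-subsystem of $\bar xx$ generates an infinite category.
\end{de}

If $\cC$ is connected and $x\in\widehat\cC$, then $x\bar x$ is clean. For a factorization $x=yz$, the $y\bar y$-bimodule $A$ corresponds to $z\bar z$. So by \S\ref{subse.q}, $A$ is clean if and only if it generates an infinite category of bimodules over each of its proper Q-subsystems.

In the next two statements, $Z\cong\bar Z$ is any self-conjugate object of $\cZ$.

\begin{lemma}\label{le.cross}
Let $y$ be a simple $1$-morphism with $\bar yy\cap\cN=\un$.
\begin{itemize}
\item[(a)] $y\bar y$ is transparent, and $y\bar y\cap\cN$ is commutative for the braiding of $\cN\cap\cT$.
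\item[(b)] Suppose also that $y\bar y\cap\cN=\un$. Let $Y\in\cN$ be a Q-system and put $A=yY\bar y$. Then multiplication $(A\cap\cN)\otimes y\bar y\to A$ is an isomorphism of algebras.
\end{itemize}
\end{lemma}
\begin{proof}
Let $W,W'$ be as in Definition \ref{def.NT}. By Frobenius reciprocity, the hypothesis says that
\[
\Hom(yW,yW')=1_y\otimes\Hom(W,W').
\]
So for $t:W\to W'$ there is $t'$ with $\sigma_{W',y}(t\otimes1)=(1\otimes t')\sigma_{W,y}$. Rotating gives $\sigma_{W',\bar y}(t'\otimes1)=(1\otimes t)\sigma_{W,\bar y}$. Together these say $\partial_{y\bar y}t=0$.

Let $Y\in\cN$ be a Q-system. By the same description of morphism spaces, every $f:W\to yY\bar y$ is a composite
\[
W\longrightarrow Wy\bar y\xrightarrow{\ \sigma_{W,y}\ }yW\bar y\xrightarrow{\ \phi\ }yY\bar y
\]
for some $\phi:W\to Y$. Multiplying $f$ by the subalgebra $y\bar y$ on the right gives $(1\otimes\phi\otimes1)(\sigma_{W,y}\otimes1)$. Multiplying on the left gives $(1\otimes\phi\otimes1)(1\otimes\sigma_{W,\bar y}^*)$, with the same normalizing scalar. The two differ by $\sigma_{W,y\bar y}$. Hence $yY\bar y\cap\cN$ commutes with $y\bar y$. Taking $Y=\un$ completes (a).

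In (b), this commutation makes multiplication a homomorphism. It is onto, as one sees by taking $\phi$ onto. Its source contains $\un$ only once, because $y\bar y\cap\cN=\un$. So the source is a Q-system, hence a simple algebra, and the map is injective.
\end{proof}

\begin{proposition}\label{pr.split}
Let $A$ be a clean Q-system in a connected amenable category. Then $A\cong(A\cap\cN)\otimes A'$ for a transparent Q-subsystem $A'$, and both factors are clean.
\end{proposition}
\begin{proof}
Write $A=x\bar x$, and factor $x=yz$ so that $\bar zz=\bar xx\cap\cN$. We claim that $\bar yy\cap\cN=\un$. If $n\in\cN$ were a non-trivial simple summand of $\bar yy$, then $\bar znz$ would embed in some $\bar zWz\cong W\bar zz$. It would thus be a subobject of $\bar xx$ lying in $\cN$ and orthogonal to $\bar zz$, which is impossible.

By Lemma \ref{le.cross}(a), $A'=y\bar y$ is transparent and $A'\cap\cN$ is commutative. A primitive Q-subsystem of $A'\cap\cN$ would generate an infinite category by connectedness. This contradicts Proposition \ref{pr.primitive}, so $A'\cap\cN=\un$.

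Next factor $z=z_1z_2$ so that $z_1\bar z_1=z\bar z\cap\cN$. As before, $z_2\bar z_2\cap\cN=\un$. The Q-system $\bar z_2z_2$ is contained in $\bar zz$, so it lies in $\cN$. It is commutative by Lemma \ref{le.cross}(a) applied to $\bar z_2$. A primitive Q-subsystem of it would generate a subcategory of $\langle\bar xx\rangle$, which is amenable, and this subcategory would be infinite because $A$ is clean. So Proposition \ref{pr.primitive} forces $z_2$ to be invertible. Hence $Y=z\bar z$ lies in $\cN$, and Lemma \ref{le.cross}(b) gives the decomposition.

Suppose $A'$ generated a finite category of bimodules over a proper Q-subsystem $B$. Apply the tensor functor $M\mapsto(A\cap\cN)\otimes M$. Then $A$ would generate a finite category of bimodules over $(A\cap\cN)\otimes B$, contrary to cleanness. The same argument applies to the other factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.cat}]
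Call a category \emph{classical} if it is equivalent to $\Rep K$ for a compact connected centerless Lie group $K$. Such a group is a finite product of simple ones, and the subcategories of $\Rep K$ correspond to subproducts. A classical category has no non-trivial grading.

We first prove that a connected amenable category $\cD$ generated by non-trivial clean Q-systems $A_1,\dots,A_r$ is classical. We use induction on the integer part of $\prod d(A_i)$, recalling that non-trivial Q-systems have dimension at least $2$. The case $r=0$ is trivial.

\medskip
{\bf (Step 1)} \emph{Suppose some $Z\cong\bar Z$ in the Drinfeld center of $\cD$ has $\cN(Z)\ne\cD$ and $A_i\cap\cN(Z)\ne\un$ for some $i$. Then $\cD$ is classical.}

Decompose every $A_i$ by Proposition \ref{pr.split}. Let $\cD_1\subseteq\cN$ be generated by the $A_i\cap\cN$, and $\cD_2\subseteq\cT$ by the $A_i'$. Each of the two families has a non-trivial member, so both categories are classical by induction. Let $\cD_3$ be the subproduct of $\cD_2$ complementary to $\cD_1\cap\cD_2$. The tensor functor $\cD_1\boxtimes\cD_3\to\cD$ is fully faithful, because $\cD_1\cap\cD_3$ is trivial. Its image contains the generators, so it is an equivalence.

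\medskip
{\bf (Step 2)} \emph{The category $\cD$ is classical.}

It is infinite by connectedness. If $r\ge2$, each $\langle A_i\rangle$ is classical by induction, and so has no non-trivial grading. Take $(Z,c)$ from Proposition \ref{pr.exists} for $\bigoplus A_i$. By Proposition \ref{pr.split}, $\cN(Z)$ and $\cT(Z)$ generate $\cD$. So Theorem \ref{th.transparent} provides a primitive Q-subsystem $B$ of some $A_i\cap\cN\cap\cT$.

If $\cN(Z)\neq\cD$, Step 1 applies. Otherwise the commutation of $\cT$ with $\cN=\cD$ is a half-braiding on $B$. Then $Z'=B\oplus\bar B$ is a self-conjugate object of the center with $\cN(Z')=\langle B\rangle$. If $\langle B\rangle\ne\cD$, Step 1 applies to $Z'$. If $\langle B\rangle=\cD$, then $\cD\simeq\Rep K$ with $K$ centerless, by Proposition \ref{pr.primitive}. Here $K$ is connected, since $\Rep(K/K^0)$ is a finite subcategory.

\medskip
{\bf (Step 3)} The category $\cC_{ad}$ is the directed union of the subcategories generated by finitely many $x\bar x$, $x\in\widehat\cC$. These are classical by Step 2. Each has exactly one unitary braiding, as in the proof of Proposition \ref{pr.primitive}. So their symmetries are compatible, and $\cC_{ad}\simeq\Rep K$ for a compact group $K$. This group is a projective limit of connected centerless Lie groups, hence connected and centerless. Every compact connected centerless group is a product of simple Lie groups \cite[Theorem 9.24]{HM}.
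\end{proof}

We close with the limits of Theorem \ref{th.main}. Infinite products occur even for compact matrix quantum groups. If $\Gamma$ is a finitely generated torsion-free amenable group, then $\cO(SO(3)^\Gamma)\rtimes\Gamma$ is finitely generated, connected, coamenable and of Kac type, with cocenter $SO(3)^\Gamma$. Each of the three hypotheses is also needed for the description of the cocenter. Without coamenability there are the cocenters of the free unitary groups $U_N^+$, whose fusion rules are non-commutative \cite{Ch1}. Without connectedness there are the finite simple groups. Without the Kac condition there is $SO_q(3)$. Whether every connected coamenable compact quantum group has a cocenter built from Drinfeld--Jimbo deformations is not decided here.

\begin{thebibliography}{KRVV}
\small
\bibitem[BDV]{BDV} J. Bichon, A. De Rijdt, S. Vaes, Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups, \emph{Comm. Math. Phys.} 262 (2006).
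\bibitem[BKLR]{BKLR} M. Bischoff, Y. Kawahigashi, R. Longo, K.-H. Rehren, \emph{Tensor categories and endomorphisms of von Neumann algebras}, Springer, 2015.
\bibitem[BV]{BV} T. Banica, R. Vergnioux, Growth estimates for discrete quantum groups, arXiv:math/0611232.
\bibitem[Ch1]{Ch1} A. Chirvasitu, Free unitary groups are (almost) simple, \emph{J. Math. Phys.} 53 (2012).
\bibitem[Ch2]{Ch2} A. Chirvasitu, Centers, cocenters and simple quantum groups, \emph{J. Pure Appl. Algebra} 218 (2014).
\bibitem[CHJP]{CHJP} Q. Chen, R. Hern\'andez Palomares, C. Jones, D. Penneys, Q-system completion for $C^*$ 2-categories, \emph{J. Funct. Anal.} 283 (2022).
\bibitem[Cr]{Cr} J. Crann, On hereditary properties of quantum group amenability, \emph{Proc. Amer. Math. Soc.} 145 (2017).
\bibitem[DR]{DR} S. Doplicher, J. E. Roberts, A new duality theory for compact groups, \emph{Invent. Math.} 98 (1989).
\bibitem[HI]{HI} F. Hiai, M. Izumi, Amenability and strong amenability for fusion algebras with applications to subfactor theory, \emph{Internat. J. Math.} 9 (1998).
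\bibitem[HM]{HM} K. H. Hofmann, S. A. Morris, \emph{The structure of compact groups}, de Gruyter, 1998.
\bibitem[KRVV]{KRVV} D. Kyed, S. Raum, S. Vaes, M. Valvekens, $L^2$-Betti numbers of rigid $C^*$-tensor categories and discrete quantum groups, arXiv:1701.06447.
\bibitem[KW]{KW} D. Kazhdan, H. Wenzl, Reconstructing monoidal categories, \emph{Adv. Soviet Math.} 16 (1993).
\bibitem[NT]{NT} S. Neshveyev, L. Tuset, \emph{Compact quantum groups and their representation categories}, Soc. Math. France, 2013.
\bibitem[NY1]{NY1} S. Neshveyev, M. Yamashita, Classification of non-Kac compact quantum groups of $SU(n)$ type, arXiv:1405.6574.
\bibitem[NY2]{NY2} S. Neshveyev, M. Yamashita, Drinfeld center and representation theory for monoidal categories, arXiv:1501.07390.
\bibitem[Oz]{Oz} N. Ozawa, A functional analysis proof of Gromov's polynomial growth theorem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).
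\bibitem[Po]{Po} S. Popa, Classification of amenable subfactors of type II, \emph{Acta Math.} 172 (1994).
\bibitem[PSV]{PSV} S. Popa, D. Shlyakhtenko, S. Vaes, Cohomology and $L^2$-Betti numbers for subfactors and quasi-regular inclusions, arXiv:1511.07329.
\bibitem[Sh]{Sh} Y. Shalom, Rigidity of commensurators and irreducible lattices, \emph{Invent. Math.} 141 (2000).
\bibitem[To]{To} R. Tomatsu, Amenable discrete quantum groups, \emph{J. Math. Soc. Japan} 58 (2006).
\bibitem[W1]{W1} S. Wang, Simple compact quantum groups I, \emph{J. Funct. Anal.} 256 (2009).
\bibitem[W2]{W2} S. Wang, On the problem of classifying simple compact quantum groups, arXiv:1303.1842.
\bibitem[Wo]{Wo} S. L. Woronowicz, Differential calculus on compact matrix pseudogroups (quantum groups), \emph{Comm. Math. Phys.} 122 (1989).
\end{thebibliography}

\end{document}
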